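# Short-range N-body Hamiltonians that are not asymptotically complete

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is about the long-time behaviour of $N$-body Hamiltonians without Galilean symmetry.

The $C^*$-algebras graded by a semilattice go back to A. Boutet de Monvel and V. Georgescu (see [ABG]), and A. Mageira worked out their general structure [Ma]. Such an algebra has a family of split quotient maps [Ma, Proposition 2.4.1]. They send a Hamiltonian $H$ to its cluster Hamiltonians $H_a$, which determine the essential spectrum of $H$. The method does not depend on the form of the kinetic energy. It covers relativistic particles and, through the symplectic algebra of V. Georgescu and A. Iftimovici [GI], particles in a constant magnetic field. The deeper question is whether the $H_a$ also describe every motion at large times. This is *asymptotic completeness*.

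For the Laplacian with short-range potentials, completeness was proved by I. M. Sigal and A. Soffer [SS], and then by G. M. Graf [Gr] and D. Yafaev [Y1]. J. Dereziński extended it to long-range potentials [D2]. Yafaev showed that it can fail when the decay is slower than $|\mathbf r|^{-1/2}$ [Y2].

In a constant magnetic field, C. Gérard and I. Łaba proved completeness when no proper subsystem is neutral, and they treated three-particle systems with a neutral pair [GL1, GL2]. T. Adachi treated one charged particle among neutral ones [Ad]. For non-quadratic kinetic energies, Mourre estimates are known under additional hypotheses [D1, Gé, Da]. M. Breeling and A. Soffer proved a three-body completeness theorem at negative energies [BS]. To our knowledge, the short-range problem for general $N$ has remained open in both the magnetic and the relativistic case.

We give a negative answer in both cases.

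- We isolate a property of cluster dispersion relations, which we call having *two valleys*.
- We show that this property allows a short-range perturbation to destroy completeness.
- We verify it for magnetic and for relativistic particles in $\mathbb R^3$.

Here are the precise statements. Let $\mathcal S^\mu$ be the set of smooth real functions on $\mathbb R^3$ with $|\partial^\alpha V(\mathbf r)|\le C_\alpha\langle\mathbf r\rangle^{-\mu}$ for all $\alpha$. These potentials are short-range when $\mu>1$.

**Theorem A.** *Let $1<\mu<2/\sqrt3$. There are charges $q_j=\pm1$ and pair potentials $V_{ij}\in\mathcal S^\mu$ such that*
$$H=\sum_{j=1}^7\tfrac12\big(p_j-\tfrac{q_j}2\,e_z\times\mathbf r_j\big)^2+\sum_{i<j}V_{ij}(\mathbf r_i-\mathbf r_j)$$
*is not asymptotically complete on $L^2(\mathbb R^{21})$. More precisely, a nonzero invariant subspace of $\mathcal H_{ac}(H)$ is orthogonal to every state that has an asymptotic velocity. In particular it is orthogonal to all bound states and all scattering channels.*

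**Theorem B.** *For the same $\mu$, the same conclusions hold on $L^2(\mathbb R^{12})$ for*
$$H=\sum_{j=1}^4\Big(\sqrt{p_j^2+m_j^2}+V_j(\mathbf r_j)\Big)+\sum_{i<j}V_{ij}(\mathbf r_i-\mathbf r_j),$$
*with suitable masses $m_j>0$ and potentials $V_j,V_{ij}\in\mathcal S^\mu$.*

The mechanism is as follows. Without Galilean symmetry, two clusters may be able to travel together at either of two velocities $\pm u$, with the same total energy and momentum. A weak oscillating potential mixes these two states and produces any velocity in between. Such a pair, which we call the *messenger*, can therefore steer itself, using its slowly growing diameter as a clock. We make it shuttle forever between two receding objects. It stays beside each of them for a fixed fraction of the elapsed time, which is long enough for short-range potentials to refocus the wave packet.

The construction of a new channel from a slowly spreading packet and a designed potential is Yafaev's idea [Y2]. We also borrow the steering of a group velocity by mixing two modes [FL], periodic focusing from accelerator optics [CS], and adiabatic Gaussian packets [Ha]. The use of dilations in Lemma 1.3 is close to arguments in small-time control [BP, AKP].

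The text is divided as follows.

- Section 1 recalls the notion of a channel and proves two lemmas of linear control.
- Section 2 defines two-valley systems and reduces them to a $2\times2$ equation.
- Section 3 constructs the potentials and a family of classical orbits.
- Section 4 stabilizes these orbits.
- Section 5 constructs the quantum states.
- Section 6 treats the two examples.

## 1. Preliminaries

### 1.1. Channels and asymptotic velocity

Let $H$ be as in Theorem A or B. In the second case, regard the origin as an additional fixed particle. For a partition $a$ of the particles, $H_a$ is obtained by deleting the potentials between different clusters.

We write $H_a=\int^\oplus H_a(\xi)\,d\xi$. In the relativistic case, $\xi$ consists of the momenta of the clusters that do not contain the origin. In the magnetic case, it consists of the $z$-momenta of all clusters and the planar pseudomomenta of the neutral ones. Put $\mathcal H_a=\int^\oplus\mathcal H_{pp}(H_a(\xi))\,d\xi$.

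**Definition 1.1.** Let $\Psi_t=e^{-itH}\Psi$.

a) $\Psi$ is a *channel state* if $\|\Psi_t-e^{-itH_a}\Phi\|\to0$ as $t\to+\infty$ for some $a$ and some $\Phi\in\mathcal H_a$. The one-cluster partition gives the bound states. Asymptotic completeness requires the channel states to form a total set.

b) $\Psi$ *has an asymptotic velocity* if the law of $(\mathbf r_1,\dots,\mathbf r_N)/t$ in $\Psi_t$ converges weakly.

c) $\Psi$ is *restless* if there are two particle coordinates $x',x''$ and uncountably many disjoint compact sets $\Sigma\subset\mathbb R^2$ with the following property. For each $\Sigma$, along some sequence $t_n\to\infty$, the law of $(x',x'')/t$ in $\Psi_t$ converges weakly to a measure carried by $\Sigma$.

**Proposition 1.2.** *Every channel state has an asymptotic velocity. A restless state is orthogonal to every state that has one.*

*Proof.* For the first claim it suffices to consider $e^{-itH_a}\Phi$ with $\Phi\in\mathcal K=1_{\{H_a\le E\}}\mathcal H_a$. Let $x$ be a particle coordinate. The velocity $\dot x=i[H_a,x]$ is decomposable and is bounded on the form domain. By the mean ergodic theorem, applied to the eigenvectors of each fibre, its time averages converge strongly on $\mathcal K$ to a bounded self-adjoint operator $\bar v$ on $\mathcal K$.

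Put $A_t=e^{itH_a}(x/t)e^{-itH_a}$. This is $x/t$ plus the time average of $\dot x$. Cutting $\Phi$ off smoothly to $|x|\le\sqrt t$ gives vectors $\Phi^t\to\Phi$ with $A_t\Phi^t\to\bar v\Phi$. Hence $(A_t\pm i)^{-1}\to(\bar v\pm i)^{-1}$ strongly on $\mathcal K$, and so $f(A_t)\to f(\bar v)$ for $f\in C_0(\mathbb R)$. Taking products over the coordinates proves the claim.

Now let $\Psi$ be restless and let $\Psi'$ have an asymptotic velocity. One of the sets $\Sigma$ is null for the limit law of $\Psi'$. Let $f$ be a cutoff equal to $1$ on $\Sigma$, evaluated at $(x',x'')/t_n$. Then
$$|\langle\Psi,\Psi'\rangle|\le\|(1-f)\Psi_{t_n}\|\,\|\Psi'\|+\|\Psi\|\,\|f\Psi'_{t_n}\|.$$
Let $n\to\infty$, and then shrink the support of $f$ to $\Sigma$. $\square$

### 1.2. Control of quadratic Hamiltonians

The *propagator* of a quadratic Hamiltonian on a compact time interval is the symplectic matrix of its flow across that interval. It depends continuously on the coefficients in $L^1$. Below, $(\xi,\eta)$ is a canonical pair, $\alpha(t)>0$ is smooth, and $\kappa$ ranges over the smooth functions supported inside the interval.

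**Lemma 1.3.** a) *The propagators of $\frac12\alpha\eta^2+\frac12\kappa\xi^2$ are dense in $Sp(2,\mathbb R)$.*

b) *Let $Q'(t)$ be a quadratic form and $\zeta(t)$ a linear form in a second canonical pair, both smooth in $t$. Suppose that at three interior times the pullbacks of $\zeta(t)$ by the flow of $Q'$ are pairwise independent. Then the propagators of*
$$\tfrac12\alpha\eta^2+\xi\zeta+Q'+\tfrac12\kappa\xi^2$$
*are dense in $Sp(4,\mathbb R)$.*

*Proof.* a) In the closure we may use instantaneous kicks $\eta\mapsto\eta+c\xi$. A kick in the middle gives the upper right entry any prescribed value. When this value is nonzero, kicks at the two ends give the diagonal entries any prescribed values.

b) Passing to the interaction picture, we may assume $Q'=0$. Let $\lambda(t)>0$ be smooth and equal to $1$ near the ends. The substitution $\xi=\lambda\tilde\xi$, $\eta=\tilde\eta/\lambda+\dot\lambda\tilde\xi/\alpha$ leaves the propagator unchanged and gives the Hamiltonian
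$$\tfrac12\alpha\lambda^{-2}\tilde\eta^2+\lambda\tilde\xi\zeta+\tfrac12\tilde\kappa\tilde\xi^2,\qquad\tilde\kappa=\kappa\lambda^2+\lambda\tfrac d{dt}(\dot\lambda/\alpha).$$
So in the closure we may use any positive step function $\lambda$ and any integrable $\tilde\kappa$.

On an interval of length $h\to0$ at time $t$, take in turn $\tilde\kappa$, $\lambda^{-2}$ or $\lambda$ equal to $c/h$. This produces instantaneously the forward flows of $\pm\tilde\xi^2$, $\tilde\eta^2$ and $\tilde\xi\zeta(t)$. By the proof of a), the first two give $Sp(2)$. Conjugation then gives the flows of $(c\tilde\xi+c'\tilde\eta)\zeta(t)$, and their commutators give those of $\pm\zeta(t)^2$. Together these generate the stabilizer $\mathcal G_t$ of $\zeta(t)$ in $Sp(4)$.

Between such instants take $\lambda\to0$ and $\tilde\kappa=\alpha\lambda^{-2}$. Along a subsequence, the evolution tends to a rotation of the first pair, which belongs to every $\mathcal G_t$. Thus the closure contains $\mathcal G_{t_3}\mathcal G_{t_2}\mathcal G_{t_1}$ for the three given times.

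Identify the forms $\zeta_i=\zeta(t_i)$ with vectors by the symplectic form $\omega$. Let $g\in Sp(4)$ satisfy $\omega(g\zeta_1,\zeta_3)\ne0$; such $g$ are dense. Choose $\zeta'$ with
$$\omega(\zeta',\zeta_2)=\omega(\zeta_1,\zeta_2)\neq0,\qquad\omega(\zeta',\zeta_3)=\omega(g\zeta_1,\zeta_3).$$
Witt's theorem gives $g_2\in\mathcal G_{t_2}$ and $g_3\in\mathcal G_{t_3}$ with $g_2\zeta_1=\zeta'$ and $g_3\zeta'=g\zeta_1$. Then $(g_3g_2)^{-1}g\in\mathcal G_{t_1}$. $\square$

**Lemma 1.4.** *Let $(e_1,f_1)$ and $(e_2,f_2)$ be bases of a real plane with $e_1\nparallel e_2$ and $f_1\nparallel f_2$. Let $L_i$ multiply $e_i$ by $\lambda_i$ and fix $f_i$. For every $c>0$ there are nonzero reals $\lambda_1,\lambda_2$ such that $L_1L_2$ has eigenvalues $\pm c$.*

*Proof.* Write $L_i=1+(\lambda_i-1)e_i\otimes e_i^*$ and $D=\det(e_i^*(e_j))$. By hypothesis $D\ne0$, and
$$\operatorname{tr}L_1L_2=D(\lambda_1+\lambda_2)+(1-D)(1+\lambda_1\lambda_2).$$
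Impose $\lambda_1\lambda_2=-c^2$ and zero trace. This prescribes the sum and the negative product of the $\lambda_i$, so a real solution exists. $\square$

## 2. Two-valley systems

### 2.1. Definition and main statement

Consider four objects, numbered $0,1,2,3$. Objects 1 and 2 form the messenger, and objects 0 and 3 are the *stations*. The positions are $R_0=0$ and $R=(R_1,R_2,R_3)\in\mathbb R^9$. We write $D_j=-i\nabla_{R_j}$ and $D_{12}=(D_1,D_2)$. Superscripts $x,y,z$ denote components.

The Hilbert space is $L^2(\mathbb R^9;\mathcal F)$, where $\mathcal F=\mathcal F_0\otimes\mathcal F_{12}\otimes\mathcal F_3$. Each factor is the $L^2$ space of finitely many real internal variables, possibly none. We call an internal vector *localized* if it lies in every polynomially weighted $L^2$ space.

Object $j$ contains a marked particle at $R_j+\rho_j$, where $\rho_j$ is a linear function of the corresponding internal variables. Let
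$$H_*=h_0+h(D_1,D_2)+h_3(D_3)+\tfrac{\nu_0}2(D_1^z+D_2^z+D_3^z)^2,\qquad\nu_0\ge0,$$
where $h_0$, $h(K)$ and $h_3(K)$ are semibounded self-adjoint operators on the three factors.

**Definition 2.1.** $H_*$ is a *two-valley system* if the following conditions hold.

a) The families $h(K)$ and $h_3(K)$ have constant domains, on which they are smooth in $K$. Their resolvents act on each polynomially weighted space and are smooth there in $K$ and in the spectral parameter. The operator $h_0$ has a localized unit null vector $\phi_0$.

b) Near $K=0$, $h_3(K)$ has a simple isolated eigenvalue $E_3(K)$. It is even in each component of $K$ and has positive definite Hessian.

c) There is $K_*=(k_0e_x,-k_0e_x)$ with $k_0>0$ such that $h$ has a simple isolated eigenvalue near $\pm K_*$ of the form
$$E(\pm K_*+\xi)=E_*\pm u(\xi_1^x+\xi_2^x)+\tfrac12\sum_{j=1,2}\ \sum_{l=x,y,z}a_j^l(\xi_j^l)^2+O(|\xi|^3).$$
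Here $u>0$, $a_1^x+a_2^x>0$, and $a_j^y,a_j^z>0$.

d) $E_*\notin\sigma(h(\pm3K_*))$. Moreover, if $\phi(K)$ is a smooth unit eigenvector for $E(K)$, then
$$\Gamma:=\big\langle\phi(K_*),e^{2ik_0(\rho_1^x-\rho_2^x)}\phi(-K_*)\big\rangle\ne0.$$

**Theorem 2.2.** *Let $H_*$ be a two-valley system and let $\mu<2/\sqrt3$. There are potentials $V_{ji}\in\mathcal S^\mu$, for $ji\in\{12,10,20,13,23\}$, such that*
$$H=H_*+\sum V_{ji}(R_j+\rho_j-R_i-\rho_i)$$
*has the following property. For some interval $I\subset(0,\infty)$ there is an isometry $\Omega$ from $L^2(I,dp)$ into the Hilbert space such that $H\Omega=\Omega\,(E_*+E_3(pe_x))$. Every vector in its range is restless for the coordinates $R_1^x+\rho_1^x$ and $R_3^x+\rho_3^x$.*

The proof occupies the rest of this section and Sections 3 to 5. We normalize $E_*=0$.

### 2.2. Reduction to two bands

Write $K_*R=k_0(R_1^x-R_2^x)$. The total potential will have the form
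$$V(R)=W_0(R)+e^{2iK_*R}W_+(R)+e^{-2iK_*R}W_-(R),\qquad W_-=\overline{W_+},$$
with bounded smooth coefficients. For a function $W(R)$, let $\widehat W$ be multiplication by its value at $(R_j+\rho_j-\rho_0)_{j=1,2,3}$. Thus $H=H_*+\widehat V$.

Fix $\chi\in C_c^\infty(\mathbb R^9)$ with small support and $\chi=1$ near $0$. Extend $E$ and $E_3$ smoothly, with compact support, beyond the region where they are used. Put
$$\mathcal E_\pm(\xi)=E(\pm K_*+\xi_{12})+E_3(\xi_3)+\tfrac{\nu_0}2(\xi_1^z+\xi_2^z+\xi_3^z)^2,$$
$$H_{\rm eff}=\begin{pmatrix}\mathcal E_+(D)&0\\0&\mathcal E_-(D)\end{pmatrix}+\mathbf W,\qquad\mathbf W=\begin{pmatrix}W_0&\Gamma W_+\\\bar\Gamma W_-&W_0\end{pmatrix}.$$
Let $\phi_3$ be a smooth unit eigenvector for $E_3$. Define
$$b_\pm(\xi)=\chi(\xi)\,\phi_0\otimes\phi(\pm K_*+\xi_{12})\otimes\phi_3(\xi_3),\qquad\mathcal J\psi=\sum_\pm e^{\pm iK_*R}b_\pm(D)\psi_\pm.$$
We write $f\simeq g$ when $\|f(t)-g(t)\|$ is integrable at $+\infty$.

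**Proposition 2.3.** *Let $\psi(t)=(\psi_+,\psi_-)$ be a smooth family of Schwartz functions with $i\partial_t\psi\simeq H_{\rm eff}\psi$. Assume that*

(i) $\|\psi\|\to1$, $\|\partial_t\psi\|=O(1)$, $\|(1-\chi(D))\psi\|\to0$ *and* $\|D_{12}\psi\|=O(t^{-0.35})$;

(ii) *within distance $t^{1/4}$ of $\operatorname{supp}\psi(t)$, we have $|W_m|\le Ct^{-0.7}$ and $|\nabla W_m|\le Ct^{-1.05}$ for $m=0,\pm$.*

*Then $e^{itH}\mathcal J\psi(t)$ converges to a unit vector.*

*Proof.* Let $b$ be a compactly supported symbol that is smooth with values in every weighted space. Its kernel $\check b(R-R')$ decreases rapidly in $R-R'$ and in $\rho$. For $R'\in\operatorname{supp}\psi(t)$, assumption (ii) and boundedness give
$$|\widehat W_m(R)-W_m(R')|\le Ct^{-1.05}\langle R-R'\rangle^5\langle\rho\rangle^5.$$
By Young's inequality,
$$\widehat W_m\,b(D)f\simeq b(D)W_mf\tag{2.1}$$
whenever $f(t)$ is bounded in $L^2$ and supported in $\operatorname{supp}\psi(t)$.

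We have $H_*\mathcal J=\mathcal J\operatorname{diag}(\mathcal E_\pm(D))$, and (2.1) gives $\widehat W_0\mathcal J\psi\simeq\mathcal JW_0\psi$. The remaining terms of $\widehat V\mathcal J\psi$ are indexed by $m,m'=\pm1$. Put $n=2m+m'$, and write $[d](\xi)=\chi(\xi)\phi_0\otimes d\otimes\phi_3(\xi_3)$ for a localized vector $d$. Since $D_{12}W_m\psi\simeq0$, we may set $\xi_{12}=0$ in $\phi$. By (2.1), the term $(m,m')$ is
$$\simeq e^{inK_*R}\,\big[e^{2imK_*\rho}\phi(m'K_*)\big](D)\,W_m\psi_{m'}.$$

Use the reduced resolvent of $h(nK_*)$ if $|n|=1$, and its resolvent if $|n|=3$. We obtain a localized vector $d=d_{mm'}$ with
$$e^{2imK_*\rho}\phi(m'K_*)=\Gamma_n\phi(nK_*)+h(nK_*)d.$$
Here $\Gamma_1=\Gamma$, $\Gamma_{-1}=\bar\Gamma$, and the first term is absent for $|n|=3$. The terms containing $\Gamma_n$ reproduce the off-diagonal part of $\mathbf W$. Therefore
$$(H-i\partial_t)\mathcal J\psi\simeq\sum_{m,m'}e^{inK_*R}\,[h(nK_*)d](D)\,W_m\psi_{m'}.\tag{2.2}$$

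Set $\Psi'=\sum e^{inK_*R}[d](D)W_m\psi_{m'}$. Then $\Psi'\to0$, and $\widehat V\Psi'\simeq0$ by (2.1). On $[d](\xi)$, the shifted symbol of $H_*$ acts as $h(nK_*)+\mathcal E_{m'}(\xi)+O(|\xi_{12}|)$. Further applications of (2.1) give
$$[d](D)\,(\mathcal E_{m'}(D)-i\partial_t)W_m\psi_{m'}\simeq\widehat W_m[d](D)\,(\mathcal E_{m'}(D)-i\partial_t)\psi_{m'}\simeq-[d](D)\,W_m(\mathbf W\psi)_{m'}\simeq0.$$
So $(H-i\partial_t)\Psi'$ is also equivalent to the right side of (2.2). Hence $e^{itH}(\mathcal J\psi-\Psi')$ has an integrable derivative. Finally, $\|\mathcal J\psi\|\to1$, because its two terms have disjoint Fourier supports. $\square$

## 3. Construction of the potentials

Fix
$$\beta=\frac{3-\sqrt3}2=0.63\ldots,\qquad\gamma=\beta-\tfrac12=0.13\ldots,$$
so that
$$\frac{1-2\gamma}\beta=\frac1{1-\gamma}=\frac2{\sqrt3}.$$
Fix also $0<\delta<1/20$ with $(1-2\delta)/(1-\gamma+\delta)>\mu$. Let $\chi_0$ be a smooth cutoff with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$.

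### 3.1. Coordinates

For $l=x,y,z$ put $C_1^l=a_1^l(a_1^l+a_2^l)^{-1/2}$ and $C_2^l=-a_2^l(a_1^l+a_2^l)^{-1/2}$. Regarding $C_j$ as a diagonal matrix, write
$$R_j=(uX,Y^y,Y^z)+C_jw\qquad(j=1,2).$$
Let $p_X$ and $k$ be the momenta conjugate to $X$ and $w$. Put $Y_0=0$ and $Y_3=(R_3^y,R_3^z)$.

We Fourier transform in $R_3^x$, call the dual variable $p$, and define $v$ by $uv=\partial_pE_3(pe_x)$. For small $p$ this is a change of variable. In these coordinates
$$\mathcal E_\pm=E_3(pe_x)\pm p_X+\tfrac12k^2+T_v+O\big(p_X^2+|\xi_{12}|^3+|\xi_3^y|^4+|\xi_3^z|^4\big).\tag{3.1}$$
Here $T_v$ is a positive definite quadratic form in the momenta of $(Y,Y_3)$. It is smooth in $v$ and does not mix $y$ with $z$.

Next we draw a self-similar staircase in the $(y,z)$-plane. Let $\vartheta:(0,\infty)\to[0,\pi/2]$ be smooth, with $\vartheta(5^{\beta/12}\ell)=\vartheta(\ell)$. Require that $\vartheta=0$ on some interval and $\vartheta=\pi/2$ on another. Put
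$$\mathcal C(\ell)=\int_0^\ell(\cos\vartheta,\sin\vartheta).$$
The parts of this curve that are parallel to an axis are its *straight pieces*. The sum of its two coordinates increases at rate at least $1$, and its curvature is $O(1/\ell)$. So it has tubular coordinates $(\ell,n)$ for $|n|<c_0\ell$, where $n$ is the signed normal distance.

Use these coordinates for $(w^y,w^z)$, and put
$$w^x=r\sin\theta,\qquad\ell=r\cos\theta,\qquad r=\tau^\beta,\qquad r'=\beta\tau^{\beta-1},\qquad Z=r'\,\nabla_wr.$$
The metric is $(dw^x)^2+(1-n\vartheta')^2d\ell^2+dn^2$. Hence $Zn=0$ everywhere. On $\{n=0\}$, and above the straight pieces, the metric is $dr^2+r^2d\theta^2+dn^2$ and $Z=\partial_\tau$.

The variable $\tau$ is the clock of the messenger. The variable $\theta$ will record the velocity of station 3. We say that a smooth function of $w$ has *degree* $d$ if it is multiplied by $5^d$ when $w$ is multiplied by $5^\beta$.

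### 3.2. The itinerary

Let $J_0=\bigcup_{j\in\mathbb Z}5^j(1,2)$ and $J_3=\bigcup_{j\in\mathbb Z}5^j(3,4)$. Choose a smooth function $F$ with
$$F(5\tau)=5F(\tau),\qquad F=0\text{ on }J_0,\qquad F=\tau\text{ on }J_3.$$
Choose a smooth $g>0$ with $g(5\tau)=g(\tau)$, $g=1$ on $J_3$, and $\int_{4/5}^3gF'^2=11/5$. Then $G(\tau)=\int_0^\tau gF'^2$ equals $\tau$ on $J_3$.

Fix a small $\theta_*>0$, and restrict to $\theta_*/2<\theta<2\theta_*$. Define
$$f=gF',\qquad s=\frac{\theta F'}{1-\theta G'},\qquad\Lambda=|Z|^2\,\frac{g\,(1-\theta G')}\theta,\qquad S_\pm=\int_0^\tau r'^2(1\pm f)\,d\tau.$$
We take $\theta_*$ so small that $\theta G'<\frac12$ and $|s|<\frac12$. Then $\Lambda$ is positive and has degree $2\gamma-1$, and
$$\Lambda s=f|Z|^2,\qquad\nabla S_\pm=(1\pm f)Z.\tag{3.2}$$

The packet will follow the vector field
$$B=s\,\partial_X+(1+fs)Z$$
on the space of $\mathbf q=(X,w,Y,Y_3)\in\mathbb R^8$. Since $1+fs=(1-\theta G')^{-1}$, it has the orbits $\mathbf q_v(t)=(X_v(t),w_v(t),0,0)$ given by
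$$n=0,\qquad\theta=\frac v{1+v},\qquad t=\tau-\theta G(\tau),\qquad X=\theta F(\tau).\tag{3.3}$$
They satisfy $X_v(5t)=5X_v(t)$ and $w_v(5t)=5^\beta w_v(t)$. Moreover,
$$X_v(t)=0\ \text{ when }\tau\in J_0,\qquad X_v(t)=vt\ \text{ when }\tau\in J_3.\tag{3.4}$$
So the messenger is beside station $i$ whenever $\tau\in J_i$.

We only use $v$ near $v_*=\theta_*/(1-\theta_*)$. We take $\theta_*$ small enough that (3.1) applies and $\chi=1$ near the corresponding momenta.

### 3.3. The potentials

The *lens strengths* are smooth functions $\kappa_{12}(\ell)$ and $\kappa_{ji}^\perp(\ell)$ of degree $-2$, and $\kappa_{ji}^\parallel(\ell)$ of degree $2\gamma-3$. Here $j=1,2$ and $i=0,3$. They will be chosen in Section 4, subject to two rules:

- all of them are supported inside the straight pieces;
- on the supports of $\kappa_{ji}^\perp$ and $\kappa_{ji}^\parallel$ we have $(\ell/\cos\theta_*)^{1/\beta}\in J_i$.

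The second rule persists for $\theta$ near $\theta_*$.

As a function of $w$, and hence of $R_1-R_2$, put
$$V_{12}=-\Lambda-\tfrac12(1+f^2)|Z|^2+\tfrac12\kappa_{12}n^2+2\operatorname{Re}\big(W_+e^{2iK_*R}\big),$$
$$W_+=\Gamma^{-1}\Lambda\sqrt{1-s^2}\;e^{i(S_+-S_-)}.$$
We multiply these expressions by a smooth cutoff in $\theta$, $n/\ell$ and $\ell$. It equals $1$ for $\theta$ near $\theta_*$, $n/\ell$ near $0$ and $\ell$ large, and it vanishes for small $\ell$.

For $\mathbf d\in\mathbb R^3$, let $(\ell_j,n_j)$ be the tubular coordinates of $(d^y/C_j^y,\,d^z/C_j^z)$, and let $\tau_j=\ell_j^{1/\beta}$. Put
$$V_{ji}(\mathbf d)=\tfrac12\big[\kappa^\parallel_{ji}(\ell_j)(d^x)^2+\kappa_{ji}^\perp(\ell_j)\,n_j^2\big]\ \chi_0\big(d^x\tau_j^{\gamma-1-\delta}\big)\,\chi_0\big(n_j\tau_j^{-1/2-\delta}\big),$$
again cut off to large $\ell_j$.

**Proposition 3.1.** *For every choice of lens strengths, these potentials belong to $\mathcal S^\mu$. Where $\tau$ and the $\tau_j$ are comparable to $t$, they satisfy the bounds in Proposition 2.3 (ii).*

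*Proof.* The amplitudes in $V_{12}$ have degree $2\gamma-1=-0.73\ldots$, and $\nabla S_\pm$ has degree $\beta-1=-0.36\ldots$. This gives (ii) for $V_{12}$. It also shows that all derivatives of $V_{12}$ are $O(|w|^{-2/\sqrt3})$.

All derivatives of $V_{ji}$ are $O(\tau_j^{-1+2\delta})$, and its gradient is $O(\tau_j^{-3/2+\delta})$. On its support $|\mathbf d|\le C\tau_j^{1-\gamma+\delta}$. The choice of $\delta$ completes the proof. $\square$

## 4. Stability of the orbits

### 4.1. The linearized Hamiltonian

Section 5 will show that the shape of the packet is governed by the quadratic Hamiltonian
$$Q=\mathbf p\cdot B'(\mathbf q_v)(\mathbf q-\mathbf q_v)+\frac{1-s^2}{2\Lambda}(p_X+fZ\cdot k)^2+\tfrac12k^2+T_v+Q_{\rm lens}.\tag{4.1}$$
Here $\mathbf p$ is conjugate to $\mathbf q$, all coefficients are evaluated at $\mathbf q_v(t)$, and
$$Q_{\rm lens}=\tfrac12\kappa_{12}n^2+\tfrac12\sum_{j,i}\Big[u^2\kappa_{ji}^\parallel(X-X_v)^2+\kappa_{ji}^\perp\Big(n\pm\frac{Y^l-Y_i^l}{C_j^l}\Big)^2\Big],$$
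where $\pm e_l$ is the normal to the current straight piece.

The numbers $C_1^l$ and $C_2^l$ are distinct and nonzero for $l=y,z$. So the three squares that involve $n$ span all quadratic forms in $n$ and $Y^l-Y_i^l$. Also, each interval of $J_i$ contains straight pieces of both directions. For $v=v_*$ we can therefore produce, on suitable disjoint subintervals of $J_i$, any of the terms
$$\tfrac12\kappa(t)(X-X_v)^2,\qquad\tfrac12\kappa(t)(Y^y-Y_i^y)^2,\qquad\tfrac12\kappa(t)(Y^z-Y_i^z)^2,\qquad\tfrac12\kappa(t)n^2.\tag{4.2}$$
The function $\kappa$ is arbitrary in the period $1\le\tau\le5$, and is extended by scaling.

Introduce the scaled displacement
$$\mathbf z=\big(t^{\gamma-1}(X-X_v),\ t^{-1/2}(w-w_v),\ t^{-1/2}Y,\ t^{-1/2}Y_3\big).$$
In terms of $\mathbf z$, its conjugate momentum and the time $\log t$, the Hamiltonian (4.1) becomes a quadratic form $\widetilde Q$. It is smooth in $v$ and periodic with period $\log5$. Let $M_v(t,t')$ be its flow.

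### 4.2. Choice of the lenses

**Proposition 4.1.** *For every $\epsilon>0$ there are lens strengths and a neighbourhood of $v_*$ on which*
$$\|M_v(t,t')\|\le C(t/t')^\epsilon\qquad(t\ge t'\ge1).$$

*Proof.* By continuity in $v$, it suffices to make the spectral radius of the one-period map less than $5^\epsilon$ at $v=v_*$.

*Step 1: comoving coordinates.* In place of the displacements of $X$ and $w$, use the linearizations at $\mathbf q_v(t)$ of $n$ and of
$$q_1=X-\theta F(\tau),\qquad q_2=\tau-\theta G(\tau)-t,\qquad q_3=\theta-\theta_*.$$
The field $\partial_t+B$ annihilates $n$. It annihilates the $q_i$ on $\{n=0\}$ and above the straight pieces. The conjugate momenta satisfy
$$p_X=p_1,\qquad p_\tau=(1-\theta G')p_2-\theta F'p_1,\qquad p_\theta=p_3-Fp_1-Gp_2.$$
Since $Z\cdot k=p_\tau$, the Hamiltonian becomes
$$\frac\alpha2(p_1+fp_2)^2+\frac{p_\tau^2}{2r'^2}+\frac{p_\theta^2}{2r^2}+\frac{p_n^2}2+T_v+n\sum_{i=1}^3c_i(t)p_i+Q_{\rm lens}.\tag{4.3}$$
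Here $\alpha=(1-s^2)(1-\theta G')^2/\Lambda$, and the $c_i$ vanish on the straight pieces.

When the lenses are off, all momenta are conserved except $p_n$. The latter changes by a combination of $p_1,p_2,p_3$.

*Step 2: the longitudinal lens at station 0.* Here $F=f=0$ and $X-X_v=q_1$. The pair $(q_1,p_1)$ decouples. By Lemma 1.3 a), we can approximate a map that multiplies $p_1$ by any nonzero number and fixes the other momenta.

*Step 3: the longitudinal lens at station 3.* Here $F=G=\tau$, $f=1$ and $\dot\tau=1+v$. Put
$$P=p_1+p_2,\qquad q=\frac{q_1+vq_2}{1+v}.$$
Then $(q,P)$ is a canonical pair, and $X-X_v=(1+v)(q+\tau q_3)$. The momentum $p_\tau$ is a multiple of $p_2-vp_1$, which Poisson commutes with $q,P,q_3,p_3$. So the controlled part of (4.3) is
$$\frac\alpha2P^2+\frac{(p_3-\tau P)^2}{2r^2}+\frac\kappa2(q+\tau q_3)^2,\qquad\alpha=\frac{v(1-v)}{(1+v)\,r'^2}.$$

Let $\mathsf m=\dot\tau/\alpha$, a constant multiple of $\tau^{2\beta-2}$. Introduce the canonical pairs
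$$(\xi,\eta)=(q+\tau q_3,\ P+\mathsf mq_3),\qquad(q_3,\pi)=(q_3,\ p_3-\tau P+\mathsf m\xi).$$
The equations of motion become
$$\dot\xi=\alpha\eta,\qquad\dot\eta=-\Big(\kappa+\frac{\mathsf m^2}{r^2}\Big)\xi+\dot{\mathsf m}q_3+\frac{\mathsf m\pi}{r^2},\qquad\dot q_3=\frac{\pi-\mathsf m\xi}{r^2},\qquad\dot\pi=\dot\tau\,\mathsf mq_3+\dot{\mathsf m}\xi.$$
The fixed shift of $\kappa$ does not change the closure of the set of propagators. Hence we are in the setting of Lemma 1.3 b), with
$$Q'=\frac{\pi^2}{2r^2}-\frac{\dot\tau\,\mathsf m}2q_3^2,\qquad\zeta=-\dot{\mathsf m}q_3-\frac{\mathsf m\pi}{r^2}.$$

The flow of $Q'$ has the solutions $q_3=\tau^{\nu_\pm}$, where $\nu_\pm$ are the two distinct real roots of
$$\nu(\nu+2\beta-1)=\beta^2\,\frac{1+v}{v(1-v)}.$$
The right side exceeds $4\beta^2>1$, so neither root equals $2-2\beta$. On these solutions, $\zeta=-\frac d{dt}(\mathsf mq_3)$ is therefore a nonzero multiple of $\tau^{\nu_\pm+2\beta-3}$. It follows that the pullbacks of $\zeta$ at any two distinct times are independent.

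By Lemma 1.3 b), we can approximate a map that multiplies $p_1+p_2$ and $p_3$ by any two nonzero numbers. It fixes $p_2-vp_1$ and the remaining momenta.

*Step 4: the transversal lenses.* Let $l\in\{y,z\}$, and let $\frac12P^l\cdot A_lP^l$ be the corresponding part of $T_v$. The lens at station $i$ involves one linear form $\lambda_i$ in $(Y^l,Y_3^l)$. By Lemma 1.3 a), it can approximately multiply the momentum $\lambda_i\cdot A_lP^l$ by any nonzero number. It fixes the momentum that commutes with $\lambda_i$. The forms $\lambda_0$ and $\lambda_3$ are independent and $A_l$ is positive definite, so Lemma 1.4 applies to these two operations.

In the same way, the last lens in (4.2) can approximately multiply $p_n$ by any nonzero number.

*Step 5: conclusion.* Use these operations on seven disjoint intervals of one period, and first suppose that they are exact. The one-period map then preserves the span of the momenta and is block triangular on it. The diagonal blocks correspond to
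$$(p_1,p_2),\qquad p_3,\qquad P^y,\qquad P^z,\qquad p_n.$$
Lemma 1.4 applies to the first block, with the bases $(p_1,p_2)$ and $(p_1+p_2,\,p_2-vp_1)$. This is where we use $v\ne0$.

We can thus give the eigenvalues of the five blocks the moduli $5^{\gamma-1}$, $5^\gamma$, $5^{-1/2}$, $5^{-1/2}$ and $5^{-1/2}$. Up to a periodic linear change, the momenta conjugate to $\mathbf z$ are
$$t^{1-\gamma}(p_1,p_2),\qquad t^{-\gamma}p_3,\qquad t^{1/2}(P^y,P^z,p_n).$$
On their span, all eigenvalues of the scaled map therefore have modulus $1$. This span is Lagrangian and the map is symplectic, so the remaining eigenvalues are their inverses.

The actual operations approximate the exact ones as closely as we wish, and eigenvalues are continuous. $\square$

## 5. The quantum states

Fix the lenses given by Proposition 4.1, for an $\epsilon$ to be specified. Let $I$ be a small compact interval of momenta $p$ for which the proposition holds, with the momentum corresponding to $v_*$ in its interior. All assertions below concern large $t$.

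### 5.1. Amplitudes

Write a function of $(t,v,\mathbf q)$ as $A=t^{(\gamma-1)/2-7/4}\widetilde A(t,v,\mathbf z)$. This rescaling is unitary. We say that $A=\mathcal O(t^d)$ if $\widetilde A$ is smooth, is supported in $|\mathbf z|\le t^{\delta/2}$, and satisfies
$$\big\|\mathbf z^\alpha\partial_{\mathbf z}^{\alpha'}(t\partial_t)^i\partial_v^j\widetilde A\big\|_{L^2}\le Ct^{d+c\epsilon}$$
for all indices. The exponent $c$ may depend on the indices but not on $\epsilon$.

The following rules are immediate from the definition of $\mathbf z$ and the scaling of the orbits.

| Operation | Change in $d$ |
|---|---|
| multiplication by $X-X_v$ | $1-\gamma$ |
| multiplication by $w-w_v$, $Y$ or $Y_3$ | $1/2$ |
| $p_X$ or $\partial_t$ | $\gamma-1$ |
| any other component of $\mathbf p$ | $-1/2$ |
| $\partial_v$ or $\partial_p$ | $\gamma$ |
| multiplication by a function of degree $d'$ | $d'$ |
| multiplication by its Taylor remainder of order $j$ at $w_v$ | $d'-j\gamma$ |

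**Lemma 5.1.** *There is a scalar function $a=\mathcal O(1)$, with $\|a\|\to1$ uniformly in $v$, such that*
$$(-i\partial_t+\dot{\mathbf q}_v\cdot\mathbf p+Q)\,a=\mathcal O(t^{-1-\delta}),$$
*where $Q$ is Weyl quantized.*

*Proof.* Solve $it\partial_t\tilde a=\widetilde Q\tilde a$, starting at $t=1$ from a normalized Gaussian. The Heisenberg evolution of $\mathbf z$ and $-i\partial_{\mathbf z}$ is given exactly by $M_v$. So the propagator has norm at most $C(t/t')^{j\epsilon}$ on the space defined by the monomials of degree at most $j$ in these operators. Duhamel's formula bounds the $v$-derivatives, and the equation bounds the $t\partial_t$-derivatives.

Now multiply by $\chi_0(t^{-\delta/2}|\mathbf z|)$. The resulting error is supported in $|\mathbf z|\ge\frac12t^{\delta/2}$, so two additional moments gain a factor $t^{-\delta}$. $\square$

Let $\sigma_1,\sigma_3$ be the Pauli matrices, and let $\operatorname{Re}$ denote the symmetric part of an operator. Put
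$$\mathcal D=-i\partial_t+\sigma_3p_X+\operatorname{Re}\big((1+f\sigma_3)Z\cdot k\big),\qquad\mathcal T=\tfrac12k^2+T_v+Q_{\rm lens},$$
$$\mathcal L=\mathcal D+\mathcal T+\Lambda\big(s\sigma_3+\sqrt{1-s^2}\,\sigma_1-1\big).$$

**Lemma 5.2.** *There is a $\mathbb C^2$-valued function $A=\mathcal O(1)$ with $\mathcal LA=\mathcal O(t^{-1-\delta})$. If $\epsilon$ is small, then $\|A\|\to1$ uniformly in $v$.*

*Proof.* Let $e_0,e_1$ be smooth real unit eigenvectors of $s\sigma_3+\sqrt{1-s^2}\,\sigma_1$ for the eigenvalues $1$ and $-1$. They have degree $0$. The last term of $\mathcal L$ is $-2\Lambda\,e_1e_1^T$.

Put $\mathcal D_{ij}=e_i^T\mathcal De_j$. We have $e_0^T\sigma_3e_0=s$, and $\mathcal D_{00}$ is symmetric with purely imaginary coefficients. Hence
$$\mathcal D_{00}=-i\partial_t+\operatorname{Re}(B\cdot\mathbf p).$$
Up to a common sign and terms of degree $-1$, both $\mathcal D_{01}$ and $\mathcal D_{10}$ equal $\sqrt{1-s^2}\,(p_X+fZ\cdot k)$. The operators $\Lambda$, $\mathcal D_{ij}$ and $\mathcal T$ change the order by $2\gamma-1$, $\gamma-1$ and $-1$ respectively.

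Define
$$a_1=\frac{\mathcal D_{10}a}{2\Lambda}=\mathcal O(t^{-\gamma}),\qquad a_2=\frac{\mathcal D_{11}a_1}{2\Lambda}=\mathcal O(t^{-2\gamma}),\qquad A=ae_0+(a_1+a_2)e_1.$$
Then
$$\mathcal LA=e_0(\mathcal D_{00}a+\mathcal D_{01}a_1+\mathcal Ta)+\mathcal D(a_2e_1)+[\mathcal T,e_0]a+\mathcal T\big((a_1+a_2)e_1\big).$$
The last three terms are $\mathcal O(t^{-1-\gamma})$.

In the first term, expand $B$ to first order at $\mathbf q_v$, and freeze the coefficients of $\mathcal D_{01}(2\Lambda)^{-1}\mathcal D_{10}$ there. The error is again $\mathcal O(t^{-1-\gamma})$. By (4.1), what remains is $e_0(-i\partial_t+\dot{\mathbf q}_v\cdot\mathbf p+Q)a$. Now apply Lemma 5.1. $\square$

### 5.2. Proof of Theorem 2.2

Let $\varphi$ be a smooth unit vector of $L^2(I)$ supported inside $I$. Define $\psi$, in the Fourier representation for $R_3^x$, by
$$\psi(t,p,\mathbf q)=e^{-itE_3(pe_x)}\,\varphi(p)\,\operatorname{diag}(e^{iS_+},e^{iS_-})\,A(t,v(p),\mathbf q).$$
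The constant Jacobian of the linear change of coordinates is absorbed in the normalization. We check that $i\partial_t\psi\simeq H_{\rm eff}\psi$.

*The kinetic energy.* Each derivative $D_{12}$ lowers the order by at least $1-\beta$, including when it falls on $e^{iS_\pm}$. So the remainder in (3.1) contributes $O(t^{-3(1-\beta)+c\epsilon})$, and $3(1-\beta)>1$.

*The potentials $V_{ji}$.* On the support of $\psi$ we have $\tau_j\asymp t$, and the cutoff in $n_j$ equals $1$. The transversal argument of $V_{ji}$ is $(w^y,w^z)+C_j^{-1}(Y-Y_i)$. Hence $n_j=n\pm(Y^l-Y_i^l)/C_j^l$ wherever the lens strengths are nonzero.

There, by (3.4) and the support rule of Section 3.3, the operator $d^x=R_j^x-R_i^x$ acts on $\varphi A$ as
$$u(X-X_v)+C_j^xw^x\quad(i=0),\qquad u(X-X_v)+C_j^xw^x-\sqrt{-1}\,\partial_p\quad(i=3).$$
These terms have orders $1-\gamma$, $\beta$ and $\gamma$. The bound
$$\big|1-\chi_0(d^x\tau_j^{\gamma-1-\delta})\big|\le C(d^x)^2\,t^{-2(1-\gamma+\delta)}$$
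therefore lets us remove the other cutoff, with error $O(t^{-1-2\delta+c\epsilon})$.

Since $1-\gamma-\beta>\gamma$, we may then replace $d^x$ by $u(X-X_v)$ and freeze all lens strengths on the orbit. The error is $O(t^{-1-\gamma+c\epsilon})$. Together with the lens term of $V_{12}$, this produces $Q_{\rm lens}$.

*The remaining terms.* By (3.2),
$$\tfrac12|\nabla S_\pm|^2-\Lambda-\tfrac12(1+f^2)|Z|^2=\Lambda(\pm s-1).$$
After conjugation by the phases, the off-diagonal entries of $\mathbf W$ equal $\Lambda\sqrt{1-s^2}$. So, up to the errors already listed, $H_{\rm eff}-i\partial_t$ acts on $A$ as $\mathcal L$. Lemma 5.2 gives
$$\|(H_{\rm eff}-i\partial_t)\psi\|=O(t^{-1-\delta+c\epsilon}).$$

Only finitely many seminorms have been used, and their exponents $c$ do not depend on $\epsilon$. Choose $\epsilon$ so small that $c\epsilon<\min(\delta,0.01)$. The error is then integrable and condition (i) of Proposition 2.3 holds. Condition (ii) follows from Proposition 3.1. Therefore
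$$\Omega\varphi=\lim_{t\to\infty}e^{itH}\mathcal J\psi(t)$$
exists and extends to a linear isometry on $L^2(I)$. Since $\|\partial_tA\|\to0$, a shift of the time variable gives $e^{-it'H}\Omega=\Omega\,e^{-it'E_3(pe_x)}$.

It remains to prove restlessness. Fix $t_0>0$ and let $t=5^mt_0$ with $m\to\infty$. By the rules of Section 5.1, all moments of $(R_1^x,R_3^x)/t$ in $\psi(t)$ converge. The limits are the moments of the image of $|\varphi|^2dp$ under
$$p\longmapsto\big(uX_v(t_0)/t_0,\ uv\big).$$
This measure is carried by a compact curve $\Sigma_{t_0}$, so the laws converge weakly. The kernel estimate used for (2.1) transfers this convergence to the marked particles in $\mathcal J\psi(t)$, and hence in $e^{-itH}\Omega\varphi$. By density it holds for every $\varphi\in L^2(I)$.

By (3.4), the function $X_{v_*}(t)/t$ is not constant, so its derivative is nonzero at some point. If $I$ is small, the curves $\Sigma_{t_0}$ are pairwise disjoint for $t_0$ near that point. Thus $\Omega\varphi$ is restless. $\square$

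## 6. Examples

In both examples we first bind a pair by a confining potential $W(\varrho)$. It is even in each coordinate, and it is a positive definite quadratic form plus a bounded smooth function. We then replace it by
$$W_L=\chi_0(|\varrho|/L)\,W+\big(1-\chi_0(|\varrho|/L)\big)L.$$
Up to the constant $L$, this potential has compact support.

Since $W_L\ge\min(c|\varrho|^2,L)-C$, the Schrödinger operators below converge in the norm resolvent sense as $L\to\infty$. Their isolated spectral projections are holomorphic in the momentum $K$ on neighbourhoods independent of $L$, so they converge with all $K$-derivatives. Uniform Agmon bounds give convergence of the eigenfunctions in $H^2$.

Condition a) of Definition 2.1 is standard in both cases: one commutes polynomial weights through the resolvent.

### 6.1. The magnetic example

Take three neutral pairs as objects 1, 2, 3, and one particle of charge $+1$ as object 0. For a pair, let $R$ be the centre of mass and $\varrho=\mathbf r_+-\mathbf r_-$. Mark the positive particle, so that $\rho=\varrho/2$.

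The gauge factor $e^{\frac i2(e_z\times R)\cdot\varrho}$ separates the centre of mass [AHS]. It commutes with all potentials, and the pair has the fibres
$$h_j(K)=-\Delta_\varrho+\tfrac14(K^x+\varrho^y)^2+\tfrac14(K^y-\varrho^x)^2+\tfrac14(K^z)^2+W_j(\varrho).$$

Remove the free motion of the total centre of mass along $z$, and measure the $R_j^z$ from $\mathbf r_0^z$. The Hamiltonian then has the form $H_*$, with $\nu_0=1$ and $h=h_1+h_2$. Here $h_0$ is the planar Landau Hamiltonian minus $\frac12$, the vector $\phi_0$ is its Gaussian ground state, and $\rho_0=(\mathbf r_0^x,\mathbf r_0^y,0)$.

**Proposition 6.1.** *There are binding potentials in $C_c^\infty(\mathbb R^3)$ for which this is a two-valley system.*

*Proof.* First take $W_j=(\varrho^x)^2+(\varrho^z)^2+\lambda\,U_j(\varrho^y)$, where $U_j$ is an even trigonometric polynomial and $\lambda>0$ is small. In this case the confinement in $\varrho^y$ is supplied by the magnetic term, and the bounds above hold for the total potential, locally uniformly in $K$. The variables separate. The ground state energy is
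$$\text{const}+\varepsilon_j(K^x)+\tfrac15(K^y)^2+\tfrac14(K^z)^2,$$
where $\varepsilon_j(k)+\frac12$ is the lowest eigenvalue of $-\partial_y^2+\frac14(k+y)^2+\lambda U_j(y)$.

To first order in $\lambda$, a term $\cos my$ in $U_j$ contributes $\lambda e^{-m^2/2}\cos mk$ to $\varepsilon_j$. So we can arrange that, in $C^2$,
$$\varepsilon_1=\varepsilon_3=-\lambda\cos k+O(\lambda^2),\qquad\varepsilon_1+\varepsilon_2=\lambda\big(\cos k-\tfrac12\big)^2+O(\lambda^2).$$
This gives b).

The sum $\varepsilon_1+\varepsilon_2$ has a nondegenerate local minimum at some $k_0$ near $\pi/3$. There $u=\varepsilon_1'(k_0)=\varepsilon_2'(-k_0)>0$, which gives c).

At $3k_0$ the sum is strictly larger, so $E_*<\inf\sigma(h(\pm3K_*))$. The number $\Gamma$ is a product of Fourier transforms of centred Gaussians and of overlaps of positive functions. Hence $\Gamma>0$, which gives d).

Truncation preserves evenness in each component of $K$. For large $L$ it also preserves the nondegenerate critical point, slightly displaced, and all the strict inequalities. $\square$

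*Proof of Theorem A.* Apply Theorem 2.2, and tensor the range of $\Omega$ with the space of the centre-of-mass motion along $z$. This subspace is invariant. It is absolutely continuous, because $E_3(pe_x)$ has nonzero derivative on $I$. Its vectors are restless, because the two coordinates involved do not depend on that motion. Now apply Proposition 1.2. $\square$

### 6.2. The relativistic example

Use the kinetic energies $\omega_m(p)=\sqrt{c^2p^2+m^2c^4}-mc^2$. Adding a constant and dividing by $c$ restores the form in Theorem B.

Object 0 is the origin, and $\nu_0=0$. Object 3 is a single particle of any mass, so b) holds. Object 1 is a single particle of small mass $m$. Object 2 is a pair with masses $\frac32$ and $3$, whose fibres are
$$h_2(K)=\omega_{3/2}\big(\tfrac13K+p\big)+\omega_3\big(\tfrac23K-p\big)+W(\varrho),\qquad p=-i\nabla_\varrho.$$

**Proposition 6.2.** *There are $c$, $m>0$ and $W\in C_c^\infty(\mathbb R^3)$ for which this is a two-valley system.*

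*Proof. Step 1: a level crossing.* Start with $\frac12p^2+W$, where
$$W=\tfrac12\big(\varpi^2(\varrho^x)^2+(\varrho^y)^2+25(\varrho^z)^2\big),\qquad1.9\le\varpi\le2.1.$$
Let $\phi_o$ and $\phi_e$ be the oscillator states with quantum numbers $(1,0,0)$ and $(0,2,0)$. Their levels cross at $\varpi=2$ and stay away from all other levels. Both states are even in $y$ and $z$, and they have opposite parities in $x$. Moreover
$$\langle\phi_e,p^x|p|^2\phi_o\rangle\ne0,\tag{6.1}$$
since exactly one term, $p^x(p^y)^2$, contributes. Fix a truncation of $W$ that preserves these properties for all such $\varpi$.

As $c\to\infty$, the resolvent of $h_2(K)$ converges in norm, with its $K$-derivatives, to that of $\frac19K^2+\frac12p^2+W$. The kinetic symbols are bounded below by $|p|/C-C$, uniformly in $c\ge1$. Hence the eigenfunctions are bounded, and so converge, in every Sobolev space.

We keep the names $\phi_o,\phi_e$ for the eigenvectors of $h_2(0)$, and write their eigenvalues as $\bar E\pm\Delta$. We have
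$$\partial_{K^x}h_2(0)=-\frac{p^x|p|^2}{27c^2}+O(c^{-4}|p|^5).$$
By (6.1), the number $b=|\langle\phi_e,\partial_{K^x}h_2(0)\phi_o\rangle|$ satisfies $0<b<c$ for large $c$.

Project $\phi_o,\phi_e$ onto the corresponding spectral subspace of $h_2(K)$ and orthonormalize symmetrically. With a suitable phase, the matrix of $h_2(K)$ on this subspace is
$$\mathbf M(K)=\bar E+\Delta\sigma_3+bK^x\sigma_1+O(|K|^2).$$
It is even in $K^y$ and in $K^z$. Its second derivatives at $0$ in each of these two variables tend to $\frac29$ times the identity as $c\to\infty$. Fix $c$ so large that they are positive definite, and that $\Delta$ has opposite signs at $\varpi=1.9$ and $\varpi=2.1$.

*Step 2: the valleys.* Let $\varpi$ decrease to the largest zero of $\Delta$. Then $\Delta\downarrow0$ and $b\to b_0\in(0,c)$. Let $E_2$ be the lower eigenvalue of $\mathbf M$, and take $m=m'\Delta$ with $m'>b_0^{-2}$ fixed. At $K=\Delta k\,e_x$ we have
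$$\Delta^{-1}\big(\omega_m+E_2-\bar E\big)\longrightarrow\omega_{m'}(k)-\sqrt{1+b_0^2k^2}$$
in $C^2_{\rm loc}$. The derivative of the limit is
$$k\Big[(m'^2+k^2/c^2)^{-1/2}-(b_0^{-4}+k^2/b_0^2)^{-1/2}\Big].$$
It has exactly one positive zero $k_1$. This zero is simple, and the sign changes there from negative to positive.

For small $\Delta$, the function $\omega_m+E_2$ on the $x$-axis therefore has a nondegenerate local minimum at some $k_0\sim\Delta k_1$. There $u=\omega_m'(k_0)>0$. On that axis, the transversal second derivatives of $E_2$ are expectations of those of $\mathbf M$, so they are positive. This proves c).

The value of $\omega_m+E_2$ at $3k_0$ is strictly larger than $E_*$, and so is the value for the upper branch. The rest of the spectrum stays at a fixed distance. Finally, $|\Gamma|$ tends to the overlap of the lower eigenvectors of $\sigma_3\pm b_0k_1\sigma_1$, which is $(1+b_0^2k_1^2)^{-1/2}\ne0$. This proves d). $\square$

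*Proof of Theorem B.* Combine Proposition 6.2, Theorem 2.2 and Proposition 1.2. The potentials $V_{10}$ and $V_{20}$ are the external ones. $\square$

**Remark 6.3.** The potentials of Section 3.3 may be taken to vanish on any prescribed ball. So the perturbation of $H_*$ can be made arbitrarily small in the norm $\sup\langle\mathbf r\rangle^\mu|V|$.

Our particles are distinguishable and our potentials are not radial. We do not claim that the exponent $2/\sqrt3$ is optimal. The construction does not decide completeness for Coulomb or rapidly decreasing potentials, or for relativistic particles without an external potential.
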